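# Matchings in Antisymmetric Schemes and the Weisfeiler-Leman Algorithm on Tournaments

Claude

*Autonomous unpublished manuscript*

**Abstract.** The schemes conjecture of Ivanyos, Karpinski and Saxena states that, for some constant $m$, every homogeneous antisymmetric $m$-scheme contains a matching. The classical argument, which also underlies the Babai-Luks isomorphism test for tournaments, needs $m=\Theta(\log n)$ for schemes on $n$ points. We prove that $m=O(\log\log n)$ suffices, even if antisymmetry is only assumed for pairs.

Consequently, on every tournament, the Weisfeiler-Leman algorithm of dimension $O(\log\log n)$ either separates all vertices or exposes a cyclic symmetry. By a known reduction, the theorem also yields deterministic factoring of polynomials over finite fields in time $n^{O(\log\log n)}(\log q)^{O(1)}$ under the generalized Riemann hypothesis.

## 1 Introduction

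Fixing a vertex of a regular tournament splits the other vertices into two halves. Repeating this $\log n$ times is the basis of the $n^{O(\log n)}$ isomorphism test of Babai and Luks [BL83]. Polynomial-time tests are known for bounded twin width [GN26], for bounded VC dimension [RS26], and for tournaments that exclude a fixed subtournament [Neu26]. For unrestricted tournaments, a basic question is for how many steps a very regular structure can resist being split faster.

The same question arises in Evdokimov's algorithm for factoring polynomials [Evd94]. Ivanyos, Karpinski and Saxena [IKS09] formalized it using *$m$-schemes*. These are colorings of tuples of length at most $m$ that are stable in the sense of the Weisfeiler-Leman algorithm ($m$-WL). A *matching* is a color which, after some points have been fixed, describes a fixed-point-free permutation of a color class. The *schemes conjecture* states that homogeneous antisymmetric $m$-schemes have matchings for some constant $m$.

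Halving produces a matching once $m$ is about $\log n$, and the constant factor was later improved [AIKS14, Guo20]. The conjecture holds for the orbit schemes of permutation groups [IKS09]; see also Ponomarenko's work on Schurian tournaments [Pon11]. Our main result improves exponentially on the halving bound, for all schemes. Throughout, $\ell(n):=1+\log_2\log_2 n$.

**Theorem 1.1.** *There is a constant $c$ such that every homogeneous antisymmetric $m$-scheme on $n\ge2$ points with $m\ge c\,\ell(n)$ has a matching. It suffices to assume antisymmetry for pairs.*

Grohe and Neuen [GN26] showed that WL needs linear dimension to decide isomorphism of tournaments, even when the twin width is bounded. Their examples are built from gadgets with $\mathbb Z_3$-symmetry. Theorem 1.1 shows that some cyclic symmetry is unavoidable in such examples, already at doubly logarithmic dimension.

**Corollary 1.2.** *Let $T$ be a tournament on $n\ge 2$ vertices and let $m\ge c\,\ell(n)+1$. Then one of the following holds.*

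1. *$m$-WL gives all vertices different colors.*
2. *Relative to some tuple of at most $m-3$ vertices, one pair color is a fixed-point-free permutation of a vertex color class. Each cycle of this permutation induces a circulant tournament.*

Assume the generalized Riemann hypothesis (GRH), and let $f$ be a squarefree polynomial of degree $n$ that splits over $\mathbb F_q$. The deterministic algorithm of [IKS09] runs in time $(n^m\log q)^{O(1)}$. It finds a proper factor unless the roots of $f$ carry a homogeneous antisymmetric $m$-scheme without matchings. With the standard reduction to the split case, we obtain the following from Theorem 1.1.

**Corollary 1.3.** *Under GRH, polynomials of degree $n$ over $\mathbb F_q$ can be factored deterministically in time $n^{O(\log\log n)}(\log q)^{O(1)}$.*

We do not reach the constant bound of the conjecture, and we do not obtain a polynomial-time isomorphism test for tournaments. The constant $c$ comes from a compactness argument and is not explicit.

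The proof first reduces to *flat* schemes, in which fixing a constant number of points creates no small non-trivial class. It then has three steps.

1. A constant number of points defines a function that behaves like a four-wise independent random function. This fails for classical geometries over finite fields, so antisymmetry is essential.
2. With constantly many new points, such functions double the logarithm of the number of classes. After $O(\log\log n)$ rounds there are $n^{\Omega(1)}$ classes.
3. A few more points split one class into singletons. This class then carries an actual group of odd order, which provides the matching.

Several ideas are borrowed. The dimension calculus follows the theory of finite structures with few types [CH03], and the decomposition in Section 4.2 is modeled on work of Chevalier and Hrushovski [ChH21]. The dichotomy in Section 4 is in the spirit of Gowers norms [Gow01], and Section 4.3 is a form of self-correction [BLR93]. The doubling resembles Nisan's generator [Nis92]. The final use of group theory is as in [IKS09]. A doubly logarithmic exponent has also recently been obtained for isomorphism of strongly regular graphs [SRG]; we do not use that result.

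Section 2 contains the preliminaries and Section 3 the reduction to flat schemes. Sections 4, 5 and 6 carry out the three steps.

## 2 Preliminaries

### 2.1 Schemes

Let $V$ be a set of $n$ points. An *$m$-scheme* on $V$ is an equivalence relation $\equiv$ on the tuples of length at most $m$, relating only tuples of equal length, such that $\bar x\equiv\bar y$ implies the following.

- **(S1)** We have $x_i=x_j\iff y_i=y_j$, and $(x_{i_1},\dots,x_{i_r})\equiv(y_{i_1},\dots,y_{i_r})$ for all index sequences of length $r\le m$.
- **(S2)** If $|\bar x|<m$, there is a permutation $\pi$ of $V$ with $\bar xz\equiv\bar y\pi(z)$ for all $z\in V$.

The equivalence classes are called *types*. Tuples $C,C'$ are *conjugate over* $B$ if $BC\equiv BC'$, and this defines the *types over $B$*. Types of single points over $B$ are called *classes over $B$*. A point is *isolated* over $B$ if its class is a singleton.

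A scheme is *homogeneous* if all points have the same type, and *oriented* if $xy\not\equiv yx$ for all $x\ne y$. A *matching* consists of a tuple $B$ with $|B|\le m-2$ and distinct points $x,y$ in one class over $B$ such that $y$ is isolated over $Bx$.

The schemes of [IKS09] color only tuples of distinct points. Recording equality patterns turns them into schemes in our sense, and antisymmetric schemes become oriented. After removing repetitions from $B$, the type of $Bxy$ is a matching in their sense. The stable $m$-WL coloring of a tournament also gives an oriented $m$-scheme.

If $Z$ is a class over $B$, then conjugacy over $B$ is a homogeneous $(m-|B|)$-scheme on $Z$. Likewise, a homogeneous $m$-scheme restricts to a homogeneous $m$-scheme on each block of an equivalence relation that is a union of types. In both cases, a matching of the restriction gives a matching of the original scheme.

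A homogeneous scheme with $n\ge2$ is *primitive* if it has only the two trivial such equivalence relations. By restricting to blocks repeatedly, every homogeneous $m$-scheme with $n\geq 2$ yields a primitive $m$-scheme.

### 2.2 Definable Matrices

A function or matrix is *$B$-definable* if it is constant on the types over $B$. We omit $B$ if it is empty. As long as the tuples involved have length at most $m$, the axioms show that sums, products, entrywise products and transposes preserve definability. Hence so does taking spectral projections. Replacing $B$ by a conjugate preserves ranks, traces and norms. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm.

In an oriented scheme we fix a definable skew-symmetric matrix $a$ whose off-diagonal entries are $\pm1$.

**Lemma 2.1.** *Consider a primitive oriented $m$-scheme with $m\ge3$. Suppose that every class over a point $x$, other than $\{x\}$, has at least $n/K$ points. Then there is a definable skew-symmetric matrix $U$ such that*

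1. *$U^{T}U$ is the projection onto the vectors of sum zero, and $U(x,y)^2\le K/n$ for all $x,y$;*
2. *$\sum_{x\notin S,\,y\in S}U(x,y)^2\ge |S|\,(n-|S|)/(2K^2n)$ for every $S\subseteq V$.*

*Proof.* The row sums of $a$ are equal and add up to zero, so they vanish. Every principal submatrix of even order is invertible modulo $2$. Hence the kernel of $a$ consists of the constant vectors.

Let $U=a(a^Ta)^{-1/2}$, defined to be zero on the kernel. This is an odd polynomial in $a$. Its rows have norm at most $1$, and each off-diagonal value occurs at least $n/K$ times in a row. This proves (1).

Since $\|U\|_F^2=n-1$, there is a type on which $U(x,y)^2\ge1/n$. Its underlying undirected graph is connected by primitivity. It has at least $n^2/K$ edges and, because of its degree, diameter at most $3K$.

We use a standard flow argument (compare [BS92]). Send one unit between every two points, divided equally among the shortest paths. The load of an edge is an entry of a symmetric definable matrix, so it is the same for all edges. It is therefore at most $2K^2$. Thus at least $|S|(n-|S|)/(2K^2)$ edges leave $S$, which gives (2). ∎

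### 2.3 Group Theory

Groups of odd order are solvable [FT63]. Every primitive solvable permutation group has a base of size at most four, that is, a set of at most four points with trivial pointwise stabilizer [Ser96].

**Lemma 2.2.** *Let $Z$ be a class over $B$ in an oriented $m$-scheme, with $|Z|\ge2$. Suppose that all points of $Z$ are isolated over $BC$ and that $|BC|+5\le m$. Then the scheme has a matching.*

*Proof.* For each conjugate $C'$ of $C$ over $B$, there is a unique permutation $\gamma$ of $Z$ with $BCz\equiv BC'\gamma(z)$. By (S2) and uniqueness, $BC\bar z\equiv BC'\gamma(\bar z)$ for all tuples $\bar z$ in $Z$ of length at most five. Conversely, if $B\bar z\equiv B\bar z'$, then (S2) gives a $C'$ with $BC\bar z\equiv BC'\bar z'$.

So the types of these tuples over $B$ are exactly the orbits of the group $\Gamma$ generated by the permutations $\gamma$. No element of $\Gamma$ swaps two points, so $|\Gamma|$ is odd.

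Take a minimal block of $\Gamma$ with at least two points, possibly $Z$ itself. Its stabilizer induces a primitive solvable group on it. Let $z_1,\dots,z_j$ be a smallest base of that group, so $1\le j\le4$. The point $z_j$ has a conjugate $y\neq z_j$ over $Bz_1\dots z_{j-1}$ inside the block, and $y$ is isolated over $Bz_1\dots z_j$. ∎

## 3 Flat Schemes

A primitive oriented scheme is *$k$-flat* if, over every tuple of length at most $k$, each class is a singleton or has at least $n^{1-1/k}$ points.

**Proposition 3.1.** *There is a constant $k\ge3$ such that every $k$-flat $m$-scheme with $m\ge3k\,\ell(n)$ has a matching.*

*Proof of Theorem 1.1.* Let $c=k^2$ and use induction on $n$. By restricting to a block, we may assume that the scheme is primitive. If it is $k$-flat, the proposition applies.

Otherwise, restrict to a class of size $n'$ with $2\le n'<n^{1-1/k}$ over at most $k$ points. Since $\ell(n')\le\ell(n)-1/k$, we have $m-k\ge c\,\ell(n')$, and the induction hypothesis applies. ∎

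*Proof of Corollary 1.2.* Suppose that some vertex class is not a singleton. Apply the theorem to this class, using tuples of length at most $m-1$. We obtain a class $Z$ over a tuple $B$ and a $B$-definable fixed-point-free permutation $\sigma$ of $Z$.

Each power $\sigma^j$ is $B$-definable. Its graph is a single type over $B$, because $Z$ is a single class. So the arc between $x$ and $\sigma^j(x)$ depends only on $j$. ∎

The rest of the paper proves Proposition 3.1.

### 3.1 Asymptotic Conventions

Suppose that for every $k\ge3$ there is a counterexample, and fix a non-principal ultrafilter on the values of $k$. From now on, every object is a sequence indexed by $k$. A statement holds if it holds for a set of indices in the ultrafilter, and *constants* do not depend on $k$. Lemma 2.2, with $C$ listing all points, shows that $n\to\infty$.

We write $s\lesssim t$ if $s\le n^\delta t$ for every constant $\delta>0$.

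- A number $s$ is *moderate* if $|s|\lesssim1$. A function is moderate if its maximum absolute value is.
- A number $s$ is *negligible* if $|s|\le n^{-\delta}$ for some constant $\delta>0$. Otherwise $|s|\gtrsim1$.
- A subset is *dense* if its density is $\gtrsim1$.

Functions on a set $Z$ carry the inner product $\langle f,g\rangle=\mathbb E_zf(z)g(z)$. We write $\approx$ if a difference has negligible norm.

An estimate proved for an arbitrary sequence of objects holds uniformly, since we may choose the worst object for each $k$. In particular, we may add up moderately many negligible errors.

Let $K=n^{1/k}$, which is moderate. There is no matching, so no point is isolated over a different point, and Lemma 2.1 applies. We fix $U$ and put $u=\sqrt n\,U$. Then $u$ is moderate and $\mathbb E_zu(x,z)^2=1-1/n$.

Let $|B|\le k$ and let $S$ be the set of points isolated over $B$. We have $S\ne V$ by Lemma 2.2. The submatrix of $U$ on $(V\setminus S)\times S$ has at most $K$ distinct rows and norm at most $1$, so its squared Frobenius norm is at most $K$. Lemma 2.1 now gives $|S|\le2K^4$. Hence there are only moderately many classes over $B$.

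### 3.2 Dimension

A *sort* is the quotient of a type of constant length by a definable equivalence relation. Its members are called *elements*. Two tuples of elements from the same sorts have the same type if they have representatives of the same type. Properties (S1) and (S2) carry over by counting representatives, and a tuple of constantly many elements is again an element. Whenever we use moderately many sorts together, their lengths have a common constant bound.

By flatness, a type of tuples has size $n^{d+o(1)}$ for an integer $d$. The same holds for sorts, because each equivalence class is a union of moderately many types over a representative. So the type of an element $B$ over an element $A$ has size $n^{d+o(1)}$ for an integer $d=\dim(B/A)$. Each sort contains moderately many types over $A$, and
$$\dim(BC/A)=\dim(B/A)+\dim(C/AB).$$

We call $B$ *algebraic* over $A$ if $\dim(B/A)=0$. The quantity
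$$I(B;C/A):=\dim(B/A)-\dim(B/AC)$$
is symmetric in $B$ and $C$ and satisfies the chain rule. If it is zero, then $B$ and $C$ are *independent over $A$*.

A uniformly random conjugate $B'$ of $B$ over $A$ has $I(B';C/A)=j$ with probability $\lesssim n^{-j}$. So every dense set of conjugates contains one that is independent from $C$ over $A$. Distinct points of $V$ are independent. A *curve over $A$* is a type over $A$ of dimension $1$.

If $f$ is a moderate $B$-definable function on $V$ and $x$ is independent from $B$, then
$$|\mathbb E_zu(x,z)f(z)|\lesssim n^{-1/2}.\tag{1}$$
Indeed, the left side is constant on the dense class of $x$, and its squares add up to at most $\|f\|^2$.

## 4 Definable Pseudorandom Functions

**Lemma 4.1.** *There is a random function $h=h_W\colon V\to[-1,1]$ with the following properties. The seed $W$ is a tuple of constant length whose distribution is constant on types, and $h_W(x)$ depends only on the type of $Wx$. Moreover:*

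- **(M1)** *$\mathbb E\,h(x)^2\gtrsim1$, and this value does not depend on $x$.*
- **(M2)** *$\mathbb E\big(\sum_{z\ne z'}M(z,z')h(z)h(z')\big)^2\lesssim\|M\|_F^2$ for every real matrix $M$.*

We call $h$ a *mask*. A quadruple is *general* over $A$ if any three of its entries have dimension $3$ over $A$. Consider the following statement.

> $(*)$ Let $Z$ be a curve over any element $A$. Let $g$ be a moderate function on $Z$, definable over some element, with $\|g\|\gtrsim1$. Then some type $\tau\subseteq Z^4$ of general quadruples over $A$ satisfies $|\mathbb E_{\bar z\in\tau}\prod_ig(z_i)|\gtrsim1$.

We first show that a counterexample to $(*)$ yields a mask. Then we show that $(*)$ is false.

### 4.1 Constructing the Mask

Let $Z$, $A$ and an $AB$-definable function $g=g_B$ violate $(*)$. For a random conjugate $B$ over $A$, we have $\mathbb E\,g_B(z)^2=\|g\|^2$. Also, $\mathbb E\prod_ig_B(z_i)$ equals the average in $(*)$ for the type of $\bar z$. So it is negligible for general $\bar z$.

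Take $z\in Z$ with representative $(x_1,\dots,x_r)$. Let $j$ be least such that $z$ is algebraic over $Ax_1\dots x_j$, and put $A'=Ax_1\dots x_{j-1}$. Over $A'$, both $z$ and $x_j$ have dimension $1$, and each is algebraic over the other. Let $\rho$ be their joint type over $A'$, and define
$$h_0(x)=u(x,w)\sum_{z':\,(z',x)\in\rho}g_B(z')\,g_{B'}(z').$$
Here $A'$ is uniform in its type, $B$ and $B'$ are drawn independently over $A$, and $w$ is uniform in $V$. The seed consists of uniformly random representatives of these elements.

The function $h_0$ is moderate. For fixed $A'$, the expected square of the sum is $\sum_{z',z''}(\mathbb E\,g_B(z')g_B(z''))^2$. This is at least $\|g\|^4$ for a dense set of points $x$. By homogeneity, $\mathbb E\,h_0(x)^2\gtrsim1$ for every $x$.

We claim that $\mathbb E\prod_ih_0(x_i)$ is negligible for every quadruple $\bar x$ of dimension at least $3$.

- Suppose $\bar x$ is general. Except with negligible probability, it is independent from $A'$. Then each of its moderately many lifts along $\rho$ is general over $A$, and the claim follows.
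- Otherwise, one entry is independent from the other three, and $\mathbb E_w\prod_iu(x_i,w)$ is negligible by (1).

Let $h$ be a product of constantly many independent copies of $h_0$, scaled into $[-1,1]$ by a moderate factor. With enough copies, the moments in the claim are at most $n^{-2}$ in absolute value, and (M1) still holds.

Expand the square in (M2). The quadruples of dimension at least $3$ contribute at most $n^{-2}(\sum|M(z,z')|)^2\le\|M\|_F^2$. In the remaining quadruples, each of the two pairs determines the other up to moderately many choices. So they contribute $\lesssim\|M\|_F^2$.

### 4.2 A Decomposition

For the rest of Section 4 we assume $(*)$. Fix a curve $Z$ over $A$. In this subsection, definability, conjugacy and dimension are all relative to $A$.

**Lemma 4.2.** *Let $\mathcal W\le\mathbb R^Z$ be the range of a $B$-definable projection. Let $g_C\in\mathcal W$ be $BC$-definable, with $\|g_C\|\gtrsim1$, and at negligible distance from a moderate $BC$-definable function. If $C',C''$ are conjugates of $C$ over $B$, drawn independently and uniformly, then*
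$$\mathbb E\langle g_{C'},g_{C''}\rangle^6\gtrsim1/\dim\mathcal W.$$

*Proof.* Take $\tau$ from $(*)$ for the moderate function. Define $\Lambda\colon\mathbb R^Z\to\mathbb R^{Z^3}$ by
$$\langle\Lambda f,F\rangle=\mathbb E_{\bar z\in\tau}f(z_1)F(z_2,z_3,z_4).$$
The last three entries range over a dense set, so $\|\Lambda\|\lesssim1$. Since $|\langle\Lambda g_{C'},g_{C'}^{\otimes3}\rangle|\gtrsim1$, the projection of $g_{C'}^{\otimes3}$ onto $\Lambda\mathcal W$ has norm $\gtrsim1$.

Let $R$ be the second moment operator of the random vector $g_{C'}^{\otimes3}$. Its compression to $\Lambda\mathcal W$ has trace $\gtrsim1$. Hence $\operatorname{tr}R^2\gtrsim1/\dim\mathcal W$, which is the assertion. ∎

**Lemma 4.3.** *The rank $d$ of a $B$-definable orthogonal projection $E$ on $\mathbb R^Z$ satisfies $d\lesssim1$ or $d\gtrsim n$.*

*Proof.* Otherwise $1/d$ and $d/n$ are negligible. Only moderately many points are algebraic over $B$. All other points $w$ satisfy $E(w,w)\lesssim d/n$, and one of them has $E(w,w)\gtrsim d/n$. For this $w$, the function $g_w=|Z|d^{-1/2}E(\cdot,w)$ has $1\lesssim\|g_w\|\lesssim1$. So it is moderate on all points that are not algebraic over $Bw$.

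Consider one of the moderately many remaining points $z$. If $z$ is not algebraic over $B$, then $|E(z,w)|\le\sqrt{E(z,z)E(w,w)}\lesssim d/n$. Otherwise $w$ is independent from $z$ over $B$, so $E(z,w)^2\lesssim1/n$. In both cases $z$ contributes negligibly to $\|g_w\|^2$. Thus Lemma 4.2 applies and gives $\mathbb E\langle g_{w'},g_{w''}\rangle^6\gtrsim1/d$.

But $\langle g_{w'},g_{w''}\rangle=d^{-1/2}g_{w'}(w'')$. So the same expectation is $\lesssim d^{-3}+1/n$, a contradiction. ∎

Let $L_B$ be the sum of the ranges of all $B$-definable projections of rank at most $\sqrt n$. The algebra of $B$-definable matrices has moderate dimension, so moderately many summands suffice. By Lemma 4.3, $L_B$ has moderate dimension. Let $P_B$ be the projection onto $L_B$, and put $Q_B=P_B-P_\emptyset$. We record four properties.

**(L1)** The space $L_B$ contains all $B$-definable functions and the indicators of all points algebraic over $B$. It is closed under pointwise products, because the entrywise square of $P_B$ has moderate rank. So $L_B$ consists of the functions that are constant on the parts of a $B$-definable partition, which we call *atoms*, and $P_B$ averages over atoms. Atoms in the same type have the same size. Thus the atom of a point $z$ independent from $B$ is dense, and $|f(z)|\lesssim\|f\|$ for all $f\in L_B$.

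**(L2)** If $C$ is algebraic over $B$, then $L_C\subseteq L_B$. To see this, add up $P_{C'}$ over the conjugates $C'$ of $C$ over $B$.

**(L3)** Consider two curves whose bases are part of $B$. A $B$-definable matrix between them maps the space $L_B$ of one into the space $L_B$ of the other, because the image is definable and has moderate dimension.

**(L4)** If $B$ and $C$ are independent over $D$, then $\|P_{DB}P_{DC}-P_D\|\lesssim n^{-1/2}$.

To prove (L4), average $P_{DB}-P_D$ over the conjugates of $B$ over $D$. The average is $D$-definable and positive semidefinite, has moderate trace, and vanishes on $L_D$. Its non-zero eigenvalues have multiplicity $\gtrsim n$, so its norm is $\lesssim1/n$. Hence the non-negative quantity $\operatorname{tr}\big((P_{DB}-P_D)(P_{DC}-P_D)\big)$ has average $\lesssim1/n$. It is constant on the dense set of conjugates of $B$ over $DC$, which proves the bound.

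We call $(B,C)$ a *link* if $I(B;C)=1$ and $Q_BQ_C\not\approx0$.

**Lemma 4.4.** *For every link $(B,C)$ there is an element $p$ of dimension $1$, algebraic over $B$ and over $C$, with $Q_BQ_C\approx Q_p$.*

*Proof.* We use the following rule.

> If $I(B;C)=1$, $I(C;D/B)=0$ and $Q_DQ_C\not\approx0$, then $Q_DQ_C\approx Q_BQ_C$.

Indeed, $I(C;D)\ge1$ by (L4), while $I(C;BD)=1$. So $I(C;B/D)=0$. By (L4), both sides are $\approx P_{BD}Q_C$.

Put $E=Q_BQ_C$, and let $\bar Q$ be the average of $Q_{C'}$ over the conjugates $C'$ of $C$ over $B$. Since $\operatorname{tr}(Q_B\bar Q)\gtrsim1$, we have $\operatorname{tr}(Q_C\bar Q)=\operatorname{tr}\bar Q^2\gtrsim1$. So $Q_CQ_{C'}\not\approx0$ for a dense set of conjugates $C'$.

Given any $D$, choose such a $C'$ independent from $CD$ over $B$. The rule gives $Q_{C'}Q_C\approx E$ and $Q_CQ_{C'}\approx Q_BQ_{C'}$. Transposing the second relation shows $E\approx Q_{C'}Q_B$. Thus $E\approx EQ_B=Q_BQ_CQ_B$. So, up to negligible errors, $Q_B$ and $Q_C$ commute and $E$ is a non-zero orthogonal projection.

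If $Q_DE\not\approx0$, then $Q_DQ_{C'}\not\approx0$, and the rule gives $Q_DQ_{C'}\approx E$. Therefore every $D$ satisfies $Q_DE\approx0$ or $Q_DE\approx E$. It follows that the operators $E,E'$ of any two links satisfy $EE'\approx0$ or $E\approx E'$.

So $\|E-E'\|<1/2$ is a definable equivalence relation on the conjugates of $(B,C)$. Let $p$ be the class of $(B,C)$. Distinct conjugates of $p$ over $B$ give almost orthogonal unit vectors in $L_B$, so there are moderately many of them. Thus $p$ is algebraic over $B$, and likewise over $C$. Hence
$$\dim p+I(B;C/p)=I(B;C)=1.$$

If $\dim p=0$, then the class $p$ is dense. It then contains a link $(B',C')$ with $B'$ independent from $B$, and (L4) gives $E\approx EE'\approx0$. This is false, so $\dim p=1$ and $I(B;C/p)=0$. Now (L2) and (L4) give $E\approx Q_p$. ∎

Two elements of dimension $1$ are either independent or *equivalent*, meaning that each is algebraic over the other. Equivalent elements have the same space $L_p$.

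Let $\mathcal P_B$ consist of the points of $Z$ that are algebraic over $B$, together with the elements $p$ obtained from links $(B,B')$ with $B'$ conjugate to $B$. This is a $B$-definable set of moderate size.

**Lemma 4.5.** *We have $Q_B\approx\sum_pQ_p$, where $p$ runs over representatives of the equivalence classes in $\mathcal P_B$.*

*Proof.* The summands are almost orthogonal by (L4). So it suffices to show that $N=L_\emptyset+\sum_pL_p$ equals $L_B$.

Otherwise, the normalized indicator of some atom has a component $g$ orthogonal to $N$ with $\|g\|\gtrsim1$. This function is definable over $B$ and one point of the atom. It vanishes on the points algebraic over $B$, so it is moderate by (L1).

Apply Lemma 4.2 with $\mathcal W=\mathbb R^Z$. Two random conjugates $g',g''$, belonging to $B',B''$, satisfy $\mathbb E\langle g',g''\rangle^6\gtrsim1/n$. Pairs with $I(B';B'')=0$ contribute $\lesssim n^{-3}$ by (L4). Pairs with $I(B';B'')\ge2$ have probability $\lesssim n^{-2}$.

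So some pair with $I(B';B'')=1$ has $\langle g',g''\rangle\not\approx0$. This pair is a link. Lemma 4.4 gives $\langle g',g''\rangle\approx\langle g',Q_pg''\rangle=0$, a contradiction. ∎

Let $y\in Z$. A function $f$ has *virtual value* $\lambda$ at $y$ if
$$f\approx\sum_jf_j\qquad\text{and}\qquad\lambda\approx\sum_jf_j(y)$$
for moderately many moderate functions $f_j\in L_{C_j}$, where each $C_j$ is independent from $y$. The virtual value may differ from $f(y)$.

**Lemma 4.6.**

1. *Virtual values are unique up to negligible errors.*
2. *Let $f\in L_B$ and $v\in L_C$ be moderate, where $B,C$ are independent and $P_\emptyset v\approx0$. Then $fv\approx\sum_pQ_p(fv)$, where $p$ runs over those representatives in $\mathcal P_{BC}$ that are independent from $B$. The summands are moderate.*

*Proof.* For (1), suppose $\sum_jf_j\approx0$. Expand each $f_j$ by Lemma 4.5. By (L1), these expansions also hold at the point $y$, and all elements $p$ that occur are independent from $y$.

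Collect the terms in $L_\emptyset$, and collect the other terms by equivalence classes of $p$. The collected terms are almost orthogonal, so each has negligible norm. By (L1), each has negligible value at $y$.

For (2), we have $P_B(fv)=fP_Bv\approx0$ by (L4). So the term in $L_\emptyset$ and the terms with $p$ algebraic over $B$ are negligible in the expansion of $fv$. The other terms are moderate because $P_p$ and $P_\emptyset$ are averaging operators. ∎

### 4.3 Using the Orientation

We show that the virtual value of the tournament $a$ on the diagonal would have to be a real square root of $-1$.

Regard $V$ as a curve over the empty tuple. By primitivity and (L1), $L_\emptyset$ consists of the constant functions. The columns $a_y=a(\cdot,y)$ have mean zero. Fix $x,q,r\in V$ with $\dim(xqr)=3$, and write $\operatorname{val}$ for the virtual value at $x$.

Expand $a_xa_q$ and $a_xa_r$ by Lemma 4.6(2), with $B=x$. If $p$ occurs in the first expansion and $p'$ in the second, then $\dim(pp'/x)=2$, so $pp'$ is independent from $x$. Multiplying the expansions and using $a_x^2\approx1$ gives
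$$\operatorname{val}(a_xa_q)\operatorname{val}(a_xa_r)\approx\operatorname{val}(a_qa_r)\approx a(x,q)\,a(x,r).\tag{2}$$

Next we write the expansion of $a_ya_q$ uniformly in $y\ne q$. By Lemma 4.6(2) and symmetry, only elements $p$ that are independent from $y$ and from $q$ are needed. Instead of choosing representatives in $\mathcal P_{yq}$, we average over each equivalence class.

A pair $\alpha$ consisting of $p$ and an atom of $L_p$ is an element equivalent to $p$. Write $\alpha(\cdot)$ for the indicator of the atom minus its density. Then $Q_p(a_ya_q)$ is a combination of these functions, with coefficients in $[-1,1]$. We discard singleton atoms, and also an atom that is the only dense atom of $L_p$. Their functions have negligible norm and negligible values at all points independent from $p$. We obtain
$$a_ya_q\approx\sum_\alpha c(y,\alpha)\,\alpha(\cdot),\tag{3}$$
where $c$ is moderate and $q$-definable. If $c(y,\alpha)\neq0$, then $\alpha$ is algebraic over $yq$ and independent from each of $y$ and $q$. Moreover, both its atom and the complement of its atom are dense.

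Define $F(y)=\sum_\alpha c(y,\alpha)\alpha(x)$ for $y\neq q$, and $F(q)=0$. By (L1), relation (3) holds at the point $x$ whenever $x$ is independent from $yq$. This is the case for all but moderately many $y$. Since $a(x,y)=-a_x(y)$, we get the first of the relations
$$F\approx-a(x,q)\,a_x,\qquad F(x)\approx\operatorname{val}(a_xa_q).\tag{4}$$
The second is the definition of the virtual value, applied to (3) with $y=x$.

**Claim.** $\operatorname{val}(Fa_r)\approx F(x)\,a(x,r)$.

*Proof.* By linearity it suffices to treat one type $Z'$ of pairs $(y,\alpha)$ over $q$ in the support of $c$. This is a curve over $q$. On $Z'$, put $\varphi(y,\alpha)=\alpha(x)$ and $v(y,\alpha)=a(y,r)$. Let $\pi$ be the operator that sums a function over each fiber of $Z'\to V$. We must show that $\pi(\varphi v)$ has virtual value $\pi(\varphi v)(x)$ at $x$.

The operator $\pi$ has moderate norm. By (L3), it maps the base space of $Z'$ into the space $L_q$ of $V$, which is almost orthogonal to $a_r$ by (L4). So Lemma 4.6(2) applies on $Z'$ and gives
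$$\varphi v\approx\sum_p\psi_p,$$
where each $p$ is algebraic over $xqr$ and independent from $x$ over $q$. Then $\pi\psi_p\in L_{pq}$, and $pq$ is independent from $x$. It therefore suffices to prove
$$\sum_p\psi_p(z)\approx\varphi(z)v(z)\qquad\text{for every }z=(x,\alpha_0)\in Z'.\tag{5}$$

Let $\Xi$ be the type of $\alpha_0$, a curve over the empty tuple. For $s\in V$, define $\varphi_s(\alpha)=\alpha(s)$ on $\Xi$. Let $f$ lie in the base space of $\Xi$. The function $s\mapsto\langle f,\varphi_s\rangle$ is constant by (L3) and has mean zero. Hence $P_\emptyset\varphi_s=0$.

Choose $s$ in the atom of $\alpha_0$ and independent from $xqr$. Then $\varphi_s(\alpha_0)\gtrsim1$. Lemma 4.6(2) on $\Xi$ gives
$$\varphi_x\varphi_s\approx\sum_{p'}\chi_{p'},$$
where each $p'$ is algebraic over $xs$ and independent from $x$. Since $\alpha_0$ is independent from $xs$, this relation also holds at $\alpha_0$ by (L1).

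Pull this expansion back to $Z'$, an operation of moderate norm, and multiply it by $v$. Each $p'r$ is independent from $z$ over $q$. So $\varphi v\varphi_s$ has virtual value $\varphi(z)v(z)\varphi_s(\alpha_0)$ at $z$.

On the other hand, multiply $\varphi v\approx\sum_p\psi_p$ by $\varphi_s$. Each $ps$ is independent from $z$ over $q$. So the same function has virtual value $\varphi_s(\alpha_0)\sum_p\psi_p(z)$ at $z$. Lemma 4.6(1) gives (5). ∎

The claim and (4) yield
$$-a(x,q)\operatorname{val}(a_xa_r)\approx a(x,r)\operatorname{val}(a_xa_q).$$
Multiply this by $a(x,q)\operatorname{val}(a_xa_r)$ and use (2). We obtain $-\operatorname{val}(a_xa_r)^2\approx1$, which is impossible. So $(*)$ is false, and Lemma 4.1 is proved. ∎

## 5 Doubling

From now on, tuples called $Y$ need not have constant length. We use only definability over them, never dimension. The total length of all tuples will be $O(\ell(n))$, so it stays below $m-5$.

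We repeatedly use the following *selection* principle. A non-negative moderate random variable with expectation $\gtrsim1$ is $\gtrsim1$ with probability $\gtrsim1$. By Markov's inequality, we can choose such an outcome at which each of constantly many further non-negative variables is $\lesssim$ its expectation.

Let $\Phi\colon V\to\mathbb R^d$ be $Y$-definable, and let $h=h_W$ be a mask. Define
$$\Phi_h(x)=\sum_zU(x,z)h(z)\Phi(z),\qquad G_{x,h}=\mathbb E_z\,u(x,z)^2h(z)^2\,\Phi(z)\Phi(z)^T,\qquad t_{x,h}=\operatorname{tr}G_{x,h}.$$
These are $YW$-definable functions of $x$. We also put $G=\mathbb E_z\Phi(z)\Phi(z)^T$.

Property (M2) has two consequences. First, if $b(z)^2\lesssim1/n$ for all $z$, then
$$\mathbb E_h\Big(\Big|\sum_zb(z)h(z)\Phi(z)\Big|^2-\sum_zb(z)^2h(z)^2|\Phi(z)|^2\Big)^2\lesssim\|G\|_F^2.\tag{6}$$
Second, for matrices $N(x)$ that do not depend on $h$,
$$\mathbb E_h\big\|\mathbb E_x\,N(x)\otimes\big(\Phi_h(x)\Phi_h(x)^T-G_{x,h}\big)\big\|_F^2\lesssim\tfrac1n\,\mathbb E|\Phi|^4\;\mathbb E\|N\|_F^2.\tag{7}$$

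To see (7), apply (M2) to each coordinate. This bounds the left side, up to a moderate factor, by
$$\sum_{z,z'}\|\mathbb E_xN(x)U(x,z)U(x,z')\|_F^2\,|\Phi(z)|^2|\Phi(z')|^2.$$
By symmetry, we may replace the last two factors by $|\Phi(z)|^4$. Since $\|U\|\le1$, the sum of the first factor over $z'$ is at most $n^{-2}\sum_x\|N(x)\|_F^2U(x,z)^2\lesssim n^{-2}\,\mathbb E\|N\|_F^2$.

Put $\theta_j=2^{-2^j}/4$, so that $\theta_{j+1}=4\theta_j^2$. We call $\Phi$ *$j$-good* if
$$d=8^{2^j},\qquad\mathbb E|\Phi|^2=1,\qquad\mathbb E|\Phi|^4\le n^{0.01},\qquad\mathbb E_{x,h}\,e_{x,h}^2\le n^{-0.8},$$
where $e_{x,h}=\max\{0,\|G_{x,h}\|-\theta_jt_{x,h}\}$. Thus no direction carries much more than a $\theta_j$-fraction of the trace of $G_{x,h}$.

**Lemma 5.1.** *Some $0$-good map is definable over three points.*

*Proof.* For random $w_1,w_2,w_3$, let
$$\Phi(z)=\bigotimes_{i=1}^3\sqrt{|u(z,w_i)|}\;\big(1,\operatorname{sgn}u(z,w_i)\big).$$
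This map is moderate, and $\mathbb E_z|\Phi|^2$ has expectation $\gtrsim1$.

The eight diagonal entries of $G_{x,h}$ are equal. Every other entry has the form $\mathbb E_zf(z)u(z,w_i)$, where $f$ is moderate and does not depend on $w_i$. Its mean square is $\lesssim1/n$. Select the points and normalize $\Phi$. ∎

**Lemma 5.2.** *Suppose that $2^{2^j}\le n^{0.01}$ and that a $j$-good map is $Y$-definable. Then a $(j+1)$-good map is definable over $Y$ and two seeds.*

*Proof.* Draw two masks $h,h'$ independently. Write $\theta=\theta_j$, and abbreviate $t_{x,h},t_{x,h'},e_{x,h},e_{x,h'}$ by $t,t',e,e'$. Note that $t,t'\lesssim1$. Define
$$\Psi(x)=\sqrt{tt'}\;\Phi_h(x)\otimes\Phi_{h'}(x).$$
Its dimension is $d^2\le n^{0.06}$. The factor $\sqrt{tt'}$ prevents errors from accumulating over the rounds.

For a fixed moderate weight $g\ge0$ on $V$, define $\Delta_g$ by
$$\mathbb E_x\,g\,\Psi\Psi^T=\mathbb E_x\,g\,tt'\,(G_{x,h}\otimes G_{x,h'})+\Delta_g.\tag{8}$$
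We claim that
$$\mathbb E_{h,h'}\|\Delta_g\|_F^2\lesssim n^{-0.99}.\tag{9}$$

First suppose that $g\,tt'$ is replaced on both sides of (8) by a moderate weight that does not depend on $h,h'$. Then (9) follows by applying (7) to one tensor factor at a time. Here we use $\mathbb E_h|\Phi_h(x)|^4\lesssim1$, which follows from (6).

The actual weight is
$$g(x)\,tt'=\mathbb E_{z,z'}\,|\Phi(z)|^2|\Phi(z')|^2\,h(z)^2h'(z')^2\;\big[g(x)u(x,z)^2u(x,z')^2\big].$$
The weights in brackets do not depend on $h,h'$. Also, $|\Phi(z)|^2|\Phi(z')|^2$ is a probability density, and $h(z)^2h'(z')^2\le1$. So (9) follows from the triangle inequality and Jensen's inequality.

Since $\|G_{x,h}\|\le\theta t+e$, we have $t\|G_{x,h}\|\le2\theta t^2+e^2/\theta$. Multiplying two such bounds gives
$$tt'\,\|G_{x,h}\otimes G_{x,h'}\|-4\theta^2t^2t'^2\lesssim(e^2+e'^2)/\theta.$$
The first term on the right of (8) has trace $\mathbb E_x\,g\,t^2t'^2$, and $|\operatorname{tr}\Delta_g|\le d\|\Delta_g\|_F$. Therefore
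$$\|\mathbb E_x\,g\Psi\Psi^T\|-\theta_{j+1}\operatorname{tr}\mathbb E_x\,g\Psi\Psi^T\lesssim\theta^{-1}\mathbb E_x(e^2+e'^2)+n^{0.03}\|\Delta_g\|_F.\tag{10}$$

By (M1) we have $\mathbb E_{x,h}t\gtrsim1$. So $\mathbb E_xt^2t'^2$ has expectation $\gtrsim1$. Select $h,h'$ such that

- $\mathbb E_xt^2t'^2\gtrsim1$ and $\mathbb E_x|\Psi|^4\lesssim1$;
- $\mathbb E_x(e^2+e'^2)\lesssim n^{-0.8}$;
- $\|\Delta_1\|_F^2\lesssim n^{-0.99}$;
- the average of $\|\Delta_g\|_F^2$ over the weights $g=u(y,\cdot)^2\,\tilde h^2$ is $\lesssim n^{-0.99}$, where $y$ is a random point and $\tilde h$ a random mask.

Then $\mathbb E|\Psi|^2\gtrsim1$ by (8), so normalizing $\Psi$ costs only a moderate factor. By (10), the new error term has mean square $\lesssim n^{-1.58}+n^{-0.93}$. So the normalized map is $(j+1)$-good. ∎

Call a map $\Phi$ *spread* if $\operatorname{tr}G\lesssim1$ and $\|G\|$ is negligible. In that case $\|G\|_F$ is negligible as well.

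**Corollary 5.3.** *Over some tuple of length $O(\ell(n))$ there is a definable spread map with $\mathbb E|\Phi|^2=1$ and $\mathbb E|\Phi|^4\le n^{0.01}$.*

*Proof.* The estimates in Lemma 5.2 are uniform in $j$ and $\Phi$, and the definition of goodness has no implicit factors. So we can iterate the lemma until $2^{2^j}>n^{0.01}$. This takes at most $\ell(n)$ rounds. By (M1), $\mathbb E_{x,h}G_{x,h}$ is a multiple of $G$ with a factor $\gtrsim1$. Hence $\|G\|\lesssim\theta_j+n^{-0.4}$. ∎

## 6 Splitting a Class

Let $H$ be the entrywise square of $U$. It is symmetric and non-negative, with row sums $1-1/n$.

Call a spread map $\Phi$ *smooth* if $|\Phi|^2\approx H\phi$ for some $\phi\ge0$ with $\mathbb E\phi\lesssim1$ and $\mathbb E\phi^2\le\sqrt n$.

Suppose that $\Phi$ is spread and $\mathbb E|\Phi|^4\le\sqrt n$. Then $\Phi_h$ is spread, because $\|U\|\le1$ and $|h|\le1$. By (6), except with negligible probability, $\Phi_h$ is also smooth, with
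$$|\Phi_h|^2\approx H(h^2|\Phi|^2).\tag{11}$$

**Lemma 6.1.** *Let $\Phi$ be smooth and $Y$-definable. There are constants $\delta>0$ and $r$ such that independently drawn masks $h_1,\dots,h_r$ have the following property with probability at least $1-1/n$. Every point $x$ with $t_{x,h_i}\ge n^{-\delta}$ for all $i$ is isolated over $Y$ and the $r$ seeds.*

*Proof.* Fix $x\ne x'$. By (6), except with negligible probability,
$$|\Phi_h(x)-\Phi_h(x')|^2\approx t_{x,h}+t_{x',h}-2\,\mathbb E_z\,u(x,z)u(x',z)h(z)^2|\Phi(z)|^2.$$
By smoothness, the last expectation is
$$\approx\mathbb E_y\,\phi(y)\;\mathbb E_z\,u(x',z)\big[u(x,z)h(z)^2u(z,y)^2\big].$$

Except with negligible probability, the seed $W$ is independent from $xx'$. Then $x'$ is independent from $xyW$ for all but moderately many $y$, and for these $y$ the inner expectation is negligible by (1). The exceptional points $y$ have negligible total weight, since $\mathbb E\phi^2\le\sqrt n$.

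So there is a constant $\delta>0$ such that, uniformly in $x\neq x'$,
$$\Pr\big[t_{x,h}\ge n^{-\delta}\text{ and }\Phi_h(x)=\Phi_h(x')\big]\le n^{-\delta}.$$
Take $r=\lceil3/\delta\rceil$ and apply a union bound over all pairs. ∎

*Proof of Proposition 3.1.* Start with the map from Corollary 5.3. By (11), (M1) and selection, one more seed gives a smooth map $\Phi$ with $\mathbb E|\Phi|^2\gtrsim1$.

For this map we have $\Pr_{x,h}[t_{x,h}\ge n^{-\delta}]\gtrsim1$. By convexity, the expected fraction of points that pass all $r$ tests in Lemma 6.1 is $\gtrsim1$. So there is a tuple $Y$ of length $O(\ell(n))$ such that the set $S$ of all points isolated over $Y$ is dense. By Lemma 2.2, $S\ne V$.

By Lemma 2.1(2), some $x\notin S$ has $(H1_S)(x)\gtrsim1$. Let $Z$ be its class over $Y$, so $|Z|\ge2$. The function
$$f=u(x,\cdot)^2\,1_S$$
is the same for all $x\in Z$, and $\mathbb Ef\gtrsim1$. Since $f\lesssim1_S$ pointwise,
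$$\langle f,H^21_S\rangle\gtrsim\langle f,H^2f\rangle=\|Hf\|^2\gtrsim1.$$

The map $y\mapsto(U(y,s))_{s\in S}$ is $Y$-definable and spread, and its squared length is $H1_S\le1$. Apply (11) to it. By (M1), the expectation of $\langle f,H(h^2H1_S)\rangle$ is $\gtrsim1$. So one more seed gives a smooth map $\Psi$ with $\langle f,|\Psi|^2\rangle\gtrsim1$.

Now apply Lemma 6.1 to $\Psi$. For every $x'\in Z$ we have
$$t_{x',h}\ge\mathbb E_z\,f(z)h(z)^2|\Psi(z)|^2.$$
The right side does not depend on $x'$, and it is $\gtrsim1$ with probability $\gtrsim1$. Hence constantly many further seeds isolate all points of $Z$. Lemma 2.2 gives a matching, contrary to the choice of our schemes. ∎

## 7 Conclusion

Oriented schemes have matchings at dimension $O(\log\log n)$. The bound has two sources: the descent to a flat scheme in Section 3, and the rounds of doubling in Section 5. All other steps fix only constantly many points.

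Each round of doubling needs seeds that are drawn independently of the previous ones, and we see no way to reuse them. The central remaining question is whether, for every constant $k$, there are arbitrarily large $k$-flat $3k$-schemes without matchings. By the argument of Lemma 2.2, they cannot be orbit schemes. The schemes conjecture predicts that they do not exist. Such highly regular structures also appear to be the main obstacle to a polynomial-time isomorphism test for tournaments.
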